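# Optimal bounds for Euclidean Epstein–Glaser products and the divergence of $\phi^4_4$ perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keller proved that Euclidean Epstein–Glaser products exist at each order. We construct such products on $\mathbb R^d$ and on closed Riemannian manifolds, with an optimal bound uniform in the order for renormalizable interactions with space-dependent couplings. We deduce that the renormalized perturbation series for the generating functional of $\phi^4$ theory on $\mathbb R^4$ diverges, for every positive mass and every choice of finite counterterms. On closed four-manifolds, the six-point function alone diverges at the rate $n!$ for almost every mass.

## 1. Setting and results

Let $M$ be $\mathbb R^d$ or a closed connected Riemannian $d$-manifold, and fix a rational $\delta>0$. A *propagator* is a symmetric complex function $P$, smooth off the diagonal of $M^2$, whose derivatives of order $j$ are $O(\mathrm{dist}^{-2\delta-j})$ near the diagonal. On $\mathbb R^d$ we also assume translation invariance. The Green function of $-\Delta+m^2$ qualifies with $\delta=(d-2)/2$ if $d\ge3$, and with every $\delta$ if $d=2$.

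A *density* $F(x,\phi)$ is a finite sum of terms $f\,D_1\phi\cdots D_j\phi$, where $f\in C_c^\infty(M)$ and the $D_i$ are differential operators. Such a term has *dimension* $j\delta+\sum\operatorname{ord}D_i$. Write $F(\phi)=\int F(x,\phi)\,dx$ and $F^h(x,\phi)=F(x,\phi+h)$. For a smooth symmetric kernel $K$, and for polynomial functionals $G,G'$ with disjoint supports, put
$$\Gamma_K=\tfrac12\Big\langle K,\frac{\delta^2}{\delta\phi^2}\Big\rangle,\qquad G\cdot_PG'=\sum_k\frac1{k!}\langle G^{(k)},P^{\otimes k}G'^{(k)}\rangle .$$

Following Keller [1], with $\hbar=1$, a *scheme* is a sequence of symmetric $n$-linear maps $E_n$ from densities to polynomial functionals such that:

- **(E1)** $E_0=1$, $E_1(F)=F$, and field-independent arguments factor out.
- **(E2)** $E_n(F_1,\dots,F_n)$ is supported in $\bigcup\operatorname{supp}F_i$. It equals $E_{|I|}(F_I)\cdot_PE_{|I^c|}(F_{I^c})$ when the supports indexed by $I$ are disjoint from the others.
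- **(E3)** $E_n(F_1,\dots,F_n)(\phi+h)=E_n(F_1^h,\dots,F_n^h)(\phi)$.

The $S$-matrix is the formal series $S(F)=\sum E_n(F^{\otimes n})/n!$. Keller reduces general local functionals to polynomial ones by Taylor expansion, so we work with the latter.

### Previous results

Keller proved existence on $\mathbb R^d$. Extensions to Riemannian manifolds are due to Dang–Herscovich, Dang–Zhang and Dappiaggi–Drago–Rinaldi [2–4]. Kopper and Müller [5] renormalized $\phi^4_4$ on manifolds by flow equations. These results do not control the dependence on the order.

For constant coupling on $\mathbb R^4$, de Calan and Rivasseau [6] proved the upper bound $C^nn!$, which was refined in [7–10]. Divergence was proved by Jaffe in dimension two [11] and by de Calan and Rivasseau in dimension three [12]. In dimension four the subtractions produce terms of both signs. Kopper [10] records that divergence had never been proved there, and I know of no later proof.

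### New results

For an integer $p\ge4$, let $\mathcal V_p$ be the space of densities whose terms have dimension at most $\min(d,p\delta)$. This covers $P(\phi)_2$, $\phi^4_3$, $\phi^6_3$ and $\phi^4_4$. Let $\|\phi\|$ be the $C^{d+1}$ norm of $\phi$, and $\|F\|$ the $C^{d+1}$ norm of the coefficients of $F$.

**Theorem 1.** *Every propagator admits a scheme, covariant under the isometries preserving $P$, with the following property. For each $p\ge4$ and each compact $B\subset M$ there is $C$ such that*
$$|E_n(F_1,\dots,F_n)(\phi)|\le C^n\big(\sqrt n+\|\phi\|\big)^{pn}\prod_i\|F_i\| \tag{1}$$
*for all $n\ge1$ and all $F_i\in\mathcal V_p$ supported in $B$. The constant is uniform over propagators with uniform derivative bounds. On $\mathbb R^d$, $E_n$ depends only on the integrated functionals $F_i(\phi)$.*

Thus the coefficient of $\lambda^n$ in $S(\lambda F)(\phi)$ is $O(C^n(n!)^{p/2-1})$. The exponent in (1) is optimal.

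**Theorem 2.** *Let $P$ be the decaying Green function of $-\Delta+m^2$ on $\mathbb R^d$, $m>0$. Let $\Theta$ be the reflection $x_1\mapsto-x_1$ combined with complex conjugation. Let $F=g\phi^p$, with $g\ge0$ nonzero and supported in $\{x_1>0\}$. There is $c>0$ such that every $\Theta$-covariant scheme satisfies*
$$E_{2n}\big((\Theta F)^{\otimes n}\otimes F^{\otimes n}\big)(0)\ge c^n(pn)!\,.$$

Now let $d=4$, $\delta=1$, $P=(-\Delta+m^2)^{-1}$, and take constant couplings:
$$V_v=\tfrac{v_1}2|\nabla\phi|^2+\tfrac{v_2}2\phi^2+\tfrac{v_4}4\phi^4 .$$
For $k\ge1$, let $\mathcal G_k(\varphi)$ be the part of $\log S(V_v)(\varphi)$ of degree $k$ in $\varphi$. These are the connected amputated Schwinger functions. On $\mathbb R^4$ they are defined by removing a volume cutoff (§5).

A *prescription* is any triple of formal series $v_1,v_2=O(\lambda)$, $v_4=\lambda+O(\lambda^2)$. This is the usual freedom of finite renormalization, with no growth condition imposed. The normalized generating functional is given by
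$$\log\langle e^{\phi(J)}\rangle=\tfrac12\langle J,PJ\rangle+\sum_{k\ge1}\mathcal G_k(PJ)\in\mathbb C[[\lambda]]. \tag{2}$$

**Theorem 3.** *Let $M=\mathbb R^4$ and $m>0$. There is a real subspace $X\subset C_c^\infty(\mathbb R^4)$ of dimension at most three such that, for every prescription, the series (2) has radius of convergence zero for almost every $J\in X$.*

On a closed four-manifold, scaled to volume 1, we apply Theorem 1 to $P-m^{-2}$ and restore the constant mode with $e^{\Gamma_{m^{-2}}}$. Let $e_1$ be a normalized real eigenfunction of $-\Delta$ with eigenvalue $\mu_1>0$. Fix $v$ by the finite-volume BPHZ conditions
$$\mathcal G_2(1)=\mathcal G_2(e_1)=0,\qquad 4!\,\mathcal G_4(1)=\lambda, \tag{3}$$
and write $6!\,\mathcal G_6(1)=\sum a_n(m^2)\lambda^n$.

**Theorem 4.** *For all $m^2>0$ outside a set of logarithmic capacity zero, and hence for almost every mass,*
$$0<\limsup_n|a_n(m^2)/n!|^{1/n}<\infty .$$

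On $\mathbb R^4$, the round sphere and the cubic torus, our counterterms have the three classical forms (§2.5). There Theorems 3 and 4 concern the usual model. I do not prove divergence of an individual Schwinger function on $\mathbb R^4$, and I do not claim local covariance in the sense of [4].

**Methods.** The construction uses Polchinski's equation [13] in position space, as in [5], with Taylor remainders handled as in Duch [14]. The lower bounds in Theorems 3 and 4 are read off at a pole of a propagator, where the theory becomes zero-dimensional. This recalls Dingle's analysis of turning points [15] and the zero-mode expansion of Brézin and Zinn-Justin [16]. Potential theory then carries the bounds away from the pole, in the spirit of Pérez-Marco [17].

## 2. Proof of Theorem 1

### 2.1 Slicing the propagator

If $M$ is closed, embed it in $\mathbb R^D$ so that its isometries act orthogonally (Mostow–Palais). Let $\pi$ be the nearest-point retraction of a tubular neighbourhood. Let $\zeta$ be a cutoff in that neighbourhood, depending only on the distance to $M$ and equal to 1 near $M$. Let $N_x$ be the orthogonal projection onto the normal space at $x$. Extend fields and densities by
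$$\tilde\phi=\zeta\,\phi\circ\pi,\qquad \tilde F(y,\Phi)=\zeta(y)F(\pi y,\Phi\circ\varsigma_y),\qquad \varsigma_y(x)=x+N_x(y-\pi y).$$
Since $\varsigma_y(\pi y)=y$, $\tilde F$ is a density on $\mathbb R^D$ of no greater dimension. Since $\pi\varsigma_y=\mathrm{id}$, we have $\widetilde{F^h}=\tilde F^{\tilde h}$ near $M$. If $M=\mathbb R^d$, take $D=d$ and $\pi=\mathrm{id}$. We now drop the tildes.

Take a smooth $0\le\chi\le1$ equal to 1 on $[0,\epsilon/2]$ and to 0 on $[\epsilon,\infty)$, where $\epsilon\le1/3$ is less than the tubular radius. For $s\ge0$ put
$$P_s(x,x')=P(x,x')\big(1-\chi(e^s|x-x'|)\big),$$
$$C_s(y,y')=(\partial_sP_s)(\pi y,\pi y')\,\chi(e^s|y-\pi y|)\,\chi(e^s|y'-\pi y'|).$$
Both kernels are smooth and vanish near the diagonal. Moreover $C_s$ is supported in $|y-y'|\le e^{-s}$, and
$$|\partial^\alpha C_s|\le c_\alpha e^{(2\delta+|\alpha|)s}. \tag{4}$$

### 2.2 Kernels

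By multilinearity, consider densities $f_iA_i$, $i\in I$, where $A_i$ is a monomial in the partial derivatives of $\phi$, of dimension $|A_i|$. Put $n=|I|$.

A *kernel* with $k$ legs is a family of complex measures $K_{x,\alpha}$ on $(\mathbb R^D)^{n+k}$. It depends measurably on an *anchor* $x\in M$ and is indexed by finitely many multi-indices $\alpha$. It represents the functional $\int_MK_x\,dx$, where
$$K_x=\sum_\alpha\int\partial^\alpha\Big(\bigotimes_{i\in I}f_i\otimes\phi^{\otimes k}\Big)\,dK_{x,\alpha}.$$
Let $\rho(x,y)$ be the diameter of $\{x,y_1,\dots,y_{n+k}\}$. Define the degree of a component and the norm by
$$\omega_\alpha=\sum_{i\in I}(d-|A_i|)+k\delta+|\alpha|-d,\qquad \|K\|_s=\sup_{x,\alpha}e^{\omega_\alpha s}\int e^{e^s\rho}\,d|K_{x,\alpha}|.$$
Taking a supremum over $\alpha$, rather than a sum, keeps the constant in Taylor's formula independent of $n$.

Assume for now that all $A_i$ have dimension at most $\min(d,p\delta)$. Our kernels at scale $s$ will be supported in $\rho\le(n-1)e^{-s}$ and will carry at most $d+1$ derivatives on each variable. The following three operations preserve these properties. Constants $c$ are independent of $I,k,s$.

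**Contraction.** The kernel $\Gamma_sK$ represents $\Gamma_{C_s}K_x$. For each pair of legs, multiply by the corresponding derivative of $C_s$ and integrate out those two variables. The loss of degree matches the growth in (4), so for $K$ with $k+2$ legs
$$\|\Gamma_sK\|_s\le c(k+1)^2\|K\|_s. \tag{5}$$

**Joining.** The kernel $B_s(K',K'')$ represents $\int\langle\delta K'_x/\delta\phi,\,C_s\,\delta K''_{x''}/\delta\phi\rangle\,dx''$, with anchor $x$. We have $\rho\le\rho'+\rho''+e^{-s}$. The anchor $x''$ lies within $n''e^{-s}$ of the contracted leg of $K'$, so it ranges over volume at most $c(n''e^{-s})^d$. The powers of $e^s$ again match the degrees, and
$$\|B_s(K',K'')\|_s\le c\,k'k''(n'')^d\,\|K'\|_s\|K''\|_s. \tag{6}$$

**Localization.** We split $K_x=(\mathcal LK)_x+(\mathcal RK)_x$. Components with $\omega_\alpha>0$ go into $\mathcal RK$ unchanged. If $\omega_\alpha\le0$, let $j$ be the least integer with $\omega_\alpha+j>0$. With $\mathbf x=(x,\dots,x)$, expand the integrand $\Psi$:
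$$\Psi(y)=\sum_{|\beta|<j}\frac{(y-\mathbf x)^\beta}{\beta!}\partial^\beta\Psi(\mathbf x)+\sum_{|\beta|=j}\frac{j(y-\mathbf x)^\beta}{\beta!}\int_0^1(1-t)^{j-1}\partial^\beta\Psi(\mathbf x+t(y-\mathbf x))\,dt .$$
The first sum goes into $\mathcal LK$ and the second into $\mathcal RK$. Thus $\mathcal LK$ is supported at $y=\mathbf x$ and has nonpositive degrees, while $\mathcal RK$ has positive degrees.

Each new index has degree at most 1, hence length $|\alpha+\beta|\le d+1$. It therefore arises from at most $2^{d+1}$ old indices. Apply the inequalities
$$\sigma^i\le i!\,e^\sigma,\qquad j\int_0^1(1-t)^{j-1}\sigma^je^{t\sigma}dt\le j!\,e^\sigma$$
with $\sigma=e^s\rho$. They give
$$\|\mathcal LK\|_s+\|\mathcal RK\|_s\le c\|K\|_s. \tag{7}$$

### 2.3 The recursion

Fix a cutoff $T\le\infty$. For $0\le s\le T$ we define $W_{I,k}=L_{I,k}+R_{I,k}$. If $I=\{i\}$, let $L_x=f_i(x)A_i(x)$, which has norm 1, and let $R=0$. For $n\ge2$ put
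$$Q_{I,k}(s)=\Gamma_sR_{I,k+2}(s)+\sum B_s\big(W_{I',k'}(s),W_{I'',k''}(s)\big),$$
$$L_{I,k}(s)=-\int_0^s\mathcal LQ_{I,k}(t)\,dt,\qquad R_{I,k}(s)=\int_s^T\mathcal RQ_{I,k}(t)\,dt .$$
The sum runs over $k'+k''=k+2$ and ordered splittings $I=I'\sqcup I''$ with $n'\ge n''\ge1$, with weight $1/2$ when $n'=n''$. So the larger factor keeps its anchor.

A nonzero term has $k=\sum\deg A_i-2e$, where $e\ge n-1$ counts the factors $C_t$. The recursion is an induction on $e$.

Since $\delta$ is rational and $\omega_\alpha\ge k\delta-d$, all positive degrees are at least $\eta(k+1)$, for a fixed $\eta>0$. The weight $e^{e^s\rho}$ increases with $s$ and equals 1 on local kernels. Hence
$$\|L_{I,k}(s)\|_s\le c\int_0^s\|Q_{I,k}(t)\|_t\,dt,\qquad \|R_{I,k}(s)\|_s\le c\int_s^Te^{-\eta(k+1)(t-s)}\|Q_{I,k}(t)\|_t\,dt. \tag{8}$$
Also $L_{I,k}=0$ for $k>p$, because $\omega_\alpha\le0$ forces $k\delta\le|A_i|\le p\delta$.

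For arbitrary monomials the same definitions apply. Only finitely many indices occur, and (5)–(8) hold with constants depending on the family of monomials. By induction, all norms are bounded by polynomials in $s$, uniformly in $T$. The same induction applied to differences gives
$$\|W^T_{I,k}(s)-W^\infty_{I,k}(s)\|_s\le e^{-\eta(T-s)/2}\operatorname{poly}(s). \tag{9}$$

### 2.4 The uniform estimate

Put $\kappa=p/2-1\ge1$.

**Proposition 5.** *There are $A,\Lambda$ such that, for all monomials of dimension at most $\min(d,p\delta)$ and all $n,k,s,T$,*
$$\|W_{I,k}(s)\|_s\le2\,n!\,A^n(\Lambda n+s)^{\kappa n+1-k/2}. \tag{10}$$
*The kernel vanishes when the exponent is negative.*

*Proof.* The last assertion follows from $k\le pn-2(n-1)$. Fix $N$ and set
$$\nu(s)=\Lambda N+s,\qquad w_n=n!\,A^{n-1}n^{-d-4},\qquad \tau_k=\max\big(1,(k-p)/2\big).$$
We prove by induction on $n\le N$ that
$$\|L_{I,k}\|_s\le w_n\nu^{\kappa(n-1)},\qquad \|R_{I,k}\|_s\le w_n\nu^{\kappa(n-1)-\tau_k}. \tag{11}$$
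These bounds imply $\|W_{I,k}\|_s\le2w_n\nu^{\kappa(n-1)-(k-p)_+/2}$, and taking $N=n$ gives (10). The case $n=1$ is clear.

If $k'+k''=k+2$, then
$$\kappa+\tfrac12(k'-p)_++\tfrac12(k''-p)_+\ge\tau_k .$$
Also $\sum k'k''\le(k+1)(pn'')^2$, since $1\le k''\le pn''$. By (6), the joining terms in $Q_{I,k}$ have norm at most
$$c(k+1)\nu^{\kappa(n-1)-\tau_k}\sum_{j\le n/2}\binom nj j^{d+2}w_jw_{n-j}\le\frac{c_1(k+1)}A\,w_n\nu^{\kappa(n-1)-\tau_k}.$$

Let $x_k$ be the supremum over $s$ of $\|R_{I,k}\|_s$ divided by its proposed bound. By (5),
$$\|Q_{I,k}\|_s\le w_n\nu^{\kappa(n-1)-\tau_k}\Big[c(k+1)^2(\Lambda N)^{\tau_k-\tau_{k+2}}x_{k+2}+\frac{c_1(k+1)}A\Big]. \tag{12}$$
For $\gamma\le\kappa N$ and $t\ge s$ we have $\nu(t)^\gamma\le\nu(s)^\gamma e^{\kappa(t-s)/\Lambda}$. So if $\Lambda\ge\max(1,2\kappa/\eta)$, then (8) gives
$$x_k\le c_2(k+1)(\Lambda N)^{\tau_k-\tau_{k+2}}x_{k+2}+c_2/A,$$
with $c_2$ independent of $A,\Lambda,N$.

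Require also $\Lambda\ge2c_2(p+1)$. For $p+2\le k\le pn$ the coefficient of $x_{k+2}$ is then at most $1/2$. Since $x_k=0$ for $k>pn$, we get $x_k\le2c_2/A$ for $k\ge p+2$. At most $p+2$ further steps, each with a bounded coefficient, give $x_k\le c_3/A$ for all $k$.

For $k\le p$, (12) now gives $\|Q_{I,k}\|_s\le c_4A^{-1}w_n\nu^{\kappa(n-1)-1}$. Since $\kappa(n-1)\ge1$, (8) gives $\|L_{I,k}\|_s\le c_5A^{-1}w_n\nu^{\kappa(n-1)}$. Choosing $A\ge\max(1,c_3,c_5)$ proves (11). ∎

### 2.5 The axioms

For a density $V$, let $W^T(s)=\sum_{n,k}W^T_{n,k}(s)(V^{\otimes n})/n!$, viewed as a formal series of functionals. Since $C_s$ vanishes near the diagonal, $\Gamma_sL=0$. The recursion therefore gives Polchinski's equation
$$-\partial_se^{W^T}=\Gamma_{C_s}e^{W^T}.$$

For finite $T$, the functional $W^T(T)=L^T(T)$ is local and involves only jets at points of $M$. Near $M\times M$, the kernel $\int_s^TC_t\,dt$ is the pullback of $P_T-P_s$. So, on fields on $M$,
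$$e^{\Gamma_{P_s}}e^{W^T(s)}=e^{\Gamma_{P_T}}e^{L^T(T)}.$$
Writing $W=W^\infty$ and using (9), we define
$$S(V)=\lim_{T\to\infty}e^{\Gamma_{P_T}}e^{L^T(T)}=e^{\Gamma_{P_s}}e^{W(s)}\qquad(s\ge0\text{ arbitrary}). \tag{13}$$
Let $E_n$ be its multilinear coefficients. Symmetry and covariance hold at every step.

**(E1).** Since $P_s$ vanishes near the diagonal, $E_1(F)=F$. A field-independent density has no legs and is never joined to another, so it factors out.

**(E2).** The functional $L_I^T(T)$ is supported in $\bigcap_{i\in I}\operatorname{supp}F_i$ and vanishes if this set is empty. So $e^{L^T(T)}$ factorizes when $V$ is a sum of two densities with disjoint supports. For smooth $K$,
$$e^{\Gamma_K}(GG')=(e^{\Gamma_K}G)\cdot_K(e^{\Gamma_K}G').$$
For large $T$, we have $P_T=P$ near the product of the two supports. Thus (E2) holds for large $T$. It passes to the limit because, by (9), the kernels converge as distributions of fixed order.

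**(E3).** Define dilations about $x$ by
$$\sigma^x_t\phi=t^\delta\phi(x+t(\cdot-x)),\qquad \sigma^x_t(fA)=t^{d-|A|}f(x+t(\cdot-x))\,A .$$
Then $(\mathcal LK)_x(F_I;\phi)$ is the sum of the coefficients of $t^a$, $a\le d$, in the expansion of $K_x(\sigma^x_tF_I;\sigma^x_t\phi)$ as $t\to0$. Moreover $\sigma_t^x(F^h)=(\sigma_t^xF)^{\sigma_t^xh}$. So $\mathcal L$ and $\mathcal R$ preserve the identity
$$K_x(F_I^h;\phi)=K_x(F_I;\phi+h).$$
Contraction and joining also preserve it, and it holds for $n=1$. Induction on $e$ gives (E3).

**Dependence on functionals.** On $\mathbb R^d$, translation invariance gives
$$\int K_x(\sigma_t^0F_I;\sigma_t^0\phi)\,dx=t^{-d}\int K_x(\sigma_t^xF_I;\sigma_t^x\phi)\,dx .$$
So all three operations are determined by integrated functionals. If $F_1$ integrates to the zero functional, so does $\sigma_t^0F_1$. Induction then shows that every $W_I$ with $1\in I$ integrates to zero.

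**Form of the counterterms.** For $V=V_v$, the bare interaction $L^T(T)$ is local, even, isometry-invariant and of dimension at most 4. On $\mathbb R^4$, $S^4$ and $\mathbb R^4/\mathbb Z^4$ it is therefore of the form $V_{v'}$, up to a constant and a total derivative.

### 2.6 Proof of (1)

Use (13) at $s=0$. The part of $E_N$ of degree $k$ is a sum over:

- partitions of the arguments into $j$ blocks, of sizes $n_i$;
- leg numbers $k_i\le pn_i$;
- pairings of $2e=\sum k_i-k$ legs by $P_0$.

The blocks are functionals supported in $B$, so we may cut $P_0$ off to have compact support. Each block has at most $c^{n_i}$ multi-indices, and its anchor ranges over volume at most $cn_i^d$. By (10), it contributes at most $c^{n_i}n_i!\,N^{\kappa n_i+1-k_i/2}$, apart from the norms of the fields and couplings.

An ordered sequence of block sizes has weight $N!/(j!\prod n_i!)$. There are at most $c^N$ sequences $(n_i,k_i)$ and at most $2^{pN}(pN)^e$ pairings. So the part of degree $k$ is bounded by $\|\phi\|^k\prod\|F_i\|$ times
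$$c^NN!\,N^{\kappa N-k/2}\sum_j\frac{N^j}{j!}\le C^NN^{(pN-k)/2}.$$
Summing over $k\le pN$ gives (1). ∎

## 3. Proof of Theorem 2

Let $G=E_n(F^{\otimes n})$. By (E1) and (E3), $G$ has degree $pn$ and leading part $F(\phi)^n$.

Let $\theta$ be the reflection. The kernel $\Pi(x,y)=P(\theta x,y)$ is smooth and pointwise positive on the open half-space. It is positive semidefinite, because its Fourier transform in the other $d-1$ coordinates is $e^{-\omega(x_1+y_1)}/2\omega$, with $\omega=\sqrt{|q|^2+m^2}$.

Fix $x_*$ in the half-space and put $\psi=\Pi(x_*,\cdot)/\sqrt{\Pi(x_*,x_*)}>0$. By Cauchy–Schwarz, $\Pi\ge\psi\otimes\psi$ as quadratic forms. By (E2) and covariance, the quantity in the theorem equals
$$\sum_k\frac1{k!}\big\langle\overline{G^{(k)}(0)},\Pi^{\otimes k}G^{(k)}(0)\big\rangle .$$
Every term is nonnegative, and the term $k=pn$ is at least $(pn)!\,F(\psi)^{2n}$. ∎

## 4. Two standard lemmas

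**Lemma 6.** *Let $f_n$ be holomorphic on a connected open set $\Omega\subset\mathbb C$, with $|f_n|^{1/n}$ locally uniformly bounded. If $\limsup|f_n|^{1/n}>0$ at one point, then this holds outside a set of logarithmic capacity zero.*

*Proof.* Let $u=\limsup n^{-1}\log|f_n|$. By the Brelot–Cartan theorem [18, §3.4], its upper regularization $u^*\ge u$ is subharmonic and equals $u$ outside a polar set. Since $u^*\not\equiv-\infty$, the set $\{u^*=-\infty\}$ is polar [18, §3.5]. ∎

Call a power series in finitely many variables *Gevrey* if its coefficients of total degree $n$ are bounded by $C^{n+1}n!$.

**Lemma 7.** *Gevrey series are closed under substitution of Gevrey series without constant term, and under inversion of maps fixing the origin with invertible linear part. The resulting constants depend only on the original ones and on the norm of the inverse linear part.*

*Proof.* In positive degree we may use the equivalent bound $C^n(n-1)!$. A coefficient of degree $n$ of the composite or inverse is a sum of products of coefficients of degrees $n_i\ge1$, with $\sum(n_i-1)=n-1$. Since $\prod(n_i-1)!\le(n-1)!$, the claim reduces to the same claim for convergent majorants. ∎

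## 5. Proof of Theorem 3

### 5.1 Graphs in infinite volume

Here $P_s$ is a Schwartz function of $x-x'$, and the kernels $W_{I,k}(s)$ are translation invariant. Call $\sum_\alpha\int d|K_{0,\alpha}|$ the *size* of a translation-invariant kernel. By (13), $\log S$ is the sum of the connected graphs with vertices $W_{I,k}(s)$ and lines $P_s$.

We use the following *tree estimate*. Suppose that in a connected graph:

- each vertex is dominated by a translation-invariant kernel;
- each line, with up to five derivatives at each end, is $O((1+|y-y'|)^{-5})$;
- some variable carries an additional integrable factor.

Bound the lines outside a spanning tree by their suprema, and integrate from the leaves. The graph is then bounded by $c^{\#\text{lines}}$ times the product of the sizes times the $L^1$ norm of the additional factor.

Multiply $V_v$ by $g(x/R)$, where $g\in C_c^\infty$ equals 1 near 0. For Schwartz $\varphi$ and $k\ge1$, the tree estimate and dominated convergence give the limit $\mathcal G_k(\varphi)$ as $R\to\infty$. The count of §2.6, restricted to connected graphs, shows that $\mathcal G_k(\varphi)$ is Gevrey in $v$.

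### 5.2 Effective vertices

Until §5.6, assume that the prescription $v(\lambda)$ is Gevrey. Let $\mathcal G_{\ell,k}$ be the coefficient of $\lambda^{\ell-1+k/2}$ in $\mathcal G_k$, so that $\ell$ is the loop order. Define $\mathcal W_{\ell,k}$ in the same way from $W(s)$, and put $\mathcal W_\ell=\sum_{k\ge2}\mathcal W_{\ell,k}$. We claim that
$$\operatorname{size}\mathcal W_{\ell,k}\le C^{\ell+k}\,\ell!\,e^{(5-k)s}, \tag{14}$$
with $C$ independent of $s$.

Say that the coefficient of $\lambda^j$ in $v_1$ or $v_2$, or of $\lambda^{j+1}$ in $v_4$, is a counterterm of order $j\ge1$. It is bounded by $c^j(j-1)!$. Consider a term with $n$ vertices, $n_2$ of them quadratic, and counterterms of orders $j_i$. Counting powers of $\lambda$ gives
$$n-n_2+\sum j_i=\ell-1+k/2 .$$
Every quadratic vertex is a counterterm. Hence $n\le\ell+k/2$, and the exponent $\gamma=n+1-k/2$ in (10) satisfies $\gamma+\sum(j_i-1)\le\ell$. Therefore
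$$(\Lambda n+s)^\gamma\prod(j_i-1)!\le e^{\Lambda n+s}\,\gamma!\prod(j_i-1)!\le e^{\Lambda n+s}\ell!\,.$$
There are at most $c^{\ell+k}$ choices of vertex types, orders and multi-indices, and $\omega_\alpha\ge k-4$. This proves (14).

Given $r\ge1$, choose $s$ with $4rCe^{-s}\le1$. For $\|\phi\|\le r$ and $k\ge1$, the derivative $D^k\mathcal W_\ell(\phi)$ is then holomorphic in $\phi$. It is dominated by a translation-invariant kernel of size at most
$$C^\ell\ell!\,e^{5s}\sum_{j\ge k}\frac{j!}{(j-k)!}r^{j-k}(Ce^{-s})^j\le2e^{5s}C^\ell\,\ell!\,k!\,. \tag{15}$$

The terms of $\mathcal W_0$ have $k=2n+2$, so no subtraction acts on them. They are the quartic tree graphs with lines $H=P-P_s$, where $\|H\|_{L^1}=O(e^{-2s})$. Summing rooted trees gives
$$\mathcal W_0'(\phi)=\Phi^3,\qquad\text{where }\Phi=\phi+H(\Phi^3).$$
Let $U$ be multiplication by $3\Phi^2$. Differentiating twice more gives
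$$\mathcal W_0''(\phi)=U(1-HU)^{-1},\qquad D^3\mathcal W_0(\phi)(h,h,h)=6\int\Phi\,\big((1-HU)^{-1}h\big)^3. \tag{16}$$

### 5.3 Expansion about a classical solution

Fix a nonzero $b\in C_c^\infty$ with $b\ge0$. The operator $bPb$ on $L^2(\{b>0\})$ is compact and positive, with a strictly positive kernel. By the Perron–Frobenius theorem, its largest eigenvalue is simple and has a positive eigenfunction $\vartheta$. Write this eigenvalue as $1/(3t_0^2)$, with $t_0>0$.

For complex $|t|<2t_0$ put
$$\Phi=tb,\qquad U=3t^2b^2,\qquad \varphi_t=\Phi-P(\Phi^3),\qquad \phi_t=\Phi-H(\Phi^3).$$
The fields $\phi_t$ have a common compact support and norms bounded independently of $s$. Fix $s$ so large that (15) applies to all of them and $\|HU\|\le1/2$ on $L^2$ and on $C^5$. By analytic continuation, (16) holds at $\phi_t$ throughout the disc. Also
$$\phi_t=\varphi_t+P_s\mathcal W_0'(\phi_t). \tag{17}$$

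For $\ell\ge2$ consider
$$Y_\ell(t)=\sum_{k\ge2}\mathcal G_{\ell,k}(\varphi_t)\in\mathbb C[[t]].$$
Each coefficient is a finite sum of absolutely convergent connected graphs, with vertices $\mathcal W_{\ell_i,k_i}$. Their first Betti number $\beta$ satisfies $\beta+\sum\ell_i=\ell$.

We regroup these graphs in the usual way. First prune the attached trees made of vertices with $\ell_i=0$. By (17), their sum replaces $\varphi_t$ by $\phi_t$. Next sum the chains of two-valent vertices with $\ell_i=0$. By (16), this replaces each line by
$$\begin{aligned}G_t&=(1-P_s\mathcal W_0''(\phi_t))^{-1}P_s=P_s+P_sU(1-PU)^{-1}P_s\\&=P_s+3t^2P_s\,b\,(1-3t^2bPb)^{-1}b\,P_s.\end{aligned} \tag{18}$$
We obtain
$$Y_\ell(t)=\sum_{\mathfrak g}\frac1{|\operatorname{Aut}\mathfrak g|}\int\big(I_{\mathfrak g}(t)-I_{\mathfrak g}(0)\big). \tag{19}$$
The sum is over connected graphs without external legs, with $\beta+\sum\ell_i=\ell$, whose vertices have valences $k_i$ satisfying $2\ell_i-2+k_i>0$. The integrand $I_{\mathfrak g}(t)$ has vertices $D^{k_i}\mathcal W_{\ell_i}(\phi_t)$ and lines $G_t$. The subtraction removes the graphs containing no field $\varphi_t$.

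Since $\sum(2\ell_i-2+k_i)=2\ell-2$, such a graph has $n\le2\ell-2$ vertices and $e=n-1+\beta\le3\ell-3$ lines. Equality $e=3\ell-3$ holds exactly for trivalent graphs with all $\ell_i=0$.

### 5.4 Upper bound

By (18), $G_t-P_s$ is meromorphic in $t$, with values in the Schwartz functions of two variables. Expand the difference in (19) telescopically. Every term contains either $G_t-P_s$ or a vertex with a compactly supported factor $\phi_t$. So the tree estimate applies, and (19) defines a meromorphic function on $|t|<2t_0$ whose Taylor series is $Y_\ell$.

On a compact set avoiding the poles of (18), the integral for each graph is bounded by $c^\ell\prod\ell_i!\,k_i!$. Summing over graphs with weight $1/|\operatorname{Aut}\mathfrak g|$ is the same as summing over sequences $(\ell_i,k_i)_{i\le n}$ and pairings of half-lines, with weight $1/(n!\prod k_i!)$. There are at most $c^\ell$ sequences, and
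$$\frac{(2e-1)!!}{n!}\prod\ell_i!\le4^e\,\beta!\prod\ell_i!\le4^{3\ell}\,\ell!\,.$$
Thus $|Y_\ell|\le c^\ell\ell!$ on every such compact set.

### 5.5 The leading pole

The pole of $G_t$ at $t_0$ is simple, with residue $a\,\xi\otimes\xi$, where $a\ne0$ and $\xi=P_s(b\vartheta)$. Put $\psi=P(b\vartheta)>0$. At $t=t_0$ we have $U\psi=b\vartheta$, so $\xi=(1-HU)\psi$. By (16),
$$\mu:=D^3\mathcal W_0(\phi_{t_0})(\xi,\xi,\xi)=6t_0\int b\psi^3>0 .$$

Only trivalent graphs contribute to the pole of order $3\ell-3$, and they all contribute the same amount. Hence
$$\lim_{t\to t_0}(t-t_0)^{3\ell-3}Y_\ell(t)=a^{3\ell-3}\mu^{2\ell-2}N_\ell ,$$
where $N_\ell$ is the number of connected pairings of $n=2\ell-2$ labelled trivalent vertices, divided by $6^nn!$.

Join the vertices in an oriented cycle using their first two half-lines, and pair the third half-lines arbitrarily. This produces $(n-1)!\,(n-1)!!$ connected pairings. So $N_\ell\ge c^\ell\ell!$ for some $c>0$.

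Apply Lemma 6 to $(t-t_0)^{3\ell-3}Y_\ell(t)/\ell!$ on the disc with the finitely many other poles removed. The upper bound extends across $t_0$ by the maximum principle. We conclude that
$$0<\limsup_\ell|Y_\ell(t)/\ell!|^{1/\ell}<\infty \tag{20}$$
for all $|t|<t_0$ outside a set of capacity zero.

### 5.6 Arbitrary prescriptions

Choose a real nonzero $b'\in C_c^\infty$ whose Rayleigh quotient $\int|\nabla b'|^2/\int b'^2$ differs from that of $b$. Let $X$ be the real span of $(-\Delta+m^2)b$, $(-\Delta+m^2)b'$ and $b^3$. The complexification of $PX$ contains $b$, $b'$ and every $\varphi_t$.

Take any prescription, and suppose that (2) has positive radius of convergence on a subset of $X$ of positive measure. The coefficient $q_n(J)$ of $\lambda^n$ is a polynomial of degree at most $2n+2$. For some $c$, the bounds $|q_n|\le c^{n+1}$ then hold for all $n$ on a bounded set $Z$ of positive measure.

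The Remez inequality of Brudnyi and Ganzburg [19] states that, for a polynomial $q$ and a ball $B\supset Z$ in $\mathbb R^j$,
$$\sup_B|q|\le(4j|B|/|Z|)^{\deg q}\sup_Z|q| .$$
So the coefficients of $q_n$ grow at most exponentially. Consequently
$$|\mathcal G_{\ell,k}(\varphi)|\le c^{\ell+k}\|\varphi\|^k \tag{21}$$
on the complexification of $PX$.

The map $v\mapsto(\mathcal G_2(b),\mathcal G_2(b'),\mathcal G_4(b))$ is Gevrey by §5.1. Its linear part is invertible by the choice of $b'$. By (21), its composite with $v(\lambda)$ converges. Lemma 7 shows that $v(\lambda)$ is Gevrey, so (20) holds.

But (21) gives $|Y_\ell(t)|\le c^{\ell+1}$ on a disc around $t=0$. This contradicts (20). ∎

## 6. Proof of Theorem 4

### 6.1 Continuation to zero mass

Put $z=m^2$. Let $\Omega$ be $\mathbb C$ with the negatives of the nonzero eigenvalues of $-\Delta$ removed. It is connected and contains 0.

After subtraction of the constant kernel $1/z$, the resolvent $(-\Delta+z)^{-1}$ is a holomorphic family of pseudodifferential operators of order $-2$ on $\Omega$. Its kernels are therefore propagators with $\delta=1$ and locally uniform bounds. Let $S'_z$ be the $S$-matrix given by Theorem 1. Its coefficients are holomorphic in $z$, since the recursion uses only multilinear operations and locally uniformly convergent integrals.

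Restoring the constant mode gives
$$S_z(V)(\phi)=\mathbb E\,S'_z(V)(\phi+z^{-1/2}\Xi),$$
where $\Xi$ is a standard Gaussian variable. Put $v=(zu_1,zu_2,z^2u_4)$ and $\hat S_z(\phi)=S_z(V_v)(z^{-1/2}\phi)$.

Consider a product in $S'_z$ whose arguments have total field degree $q$. Its part of degree $k$ acquires the factor $z^{(q-k)/2}$, and $q-k$ is even and nonnegative. Its part of degree $q$ is the pointwise product of the arguments. So the coefficients of $\hat S_z$, as a series in $u_1,u_2,u_4$, are holomorphic on $\Omega$, and
$$\hat S_0(\phi)=\mathbb E\exp V_{(u_1,u_2,u_4)}(\phi+\Xi). \tag{22}$$
By (1) and $\mathbb E|\Xi|^{4n}\le(4n)^{2n}$, the series $\hat S_z$ is Gevrey, uniformly for bounded $\phi$ and locally uniformly on $\Omega\setminus\{0\}$. The maximum principle extends this to $\Omega$.

Let $\gamma_k(\psi)=k!\,z^{-k/2}\mathcal G_k(\psi)$. These are the derivatives of $\log\hat S_z$ at zero. They are Gevrey by Lemma 7 and Cauchy's estimates. To first order,
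$$\gamma_2(1)=u_2+3u_4,\qquad\gamma_2(e_1)=\mu_1u_1+u_2+3u_4,\qquad\gamma_4(1)=6u_4 .$$
This linear map is invertible and independent of $z$. By Lemma 7, the conditions (3) have a unique formal solution. With $u=\lambda/z^2$, it gives
$$\gamma_6(1)=\sum_nc_n(z)u^n,\qquad a_n(z)=z^{3-2n}c_n(z).$$
The $c_n$ are holomorphic on $\Omega$ and satisfy $|c_n|\le C^nn!$ locally uniformly. By Lemma 6, it remains to prove $c_n(0)\ge c^nn!$ for some $c>0$.

### 6.2 The zero-dimensional model

We derive a differential equation, in the manner of [20]. By (22) and a Gaussian shift, at $z=0$ the conditions (3) describe the formal probability weight proportional to $\exp(-ax^2/2+yx^4/4)$, where $a=1-u_2$ and $y=u_4$. Its moments are
$$m_2=1,\qquad m_4=3+u,\qquad m_6=15+15u+w(u),$$
where $w(u)=\sum c_n(0)u^n=O(u^2)$ is the sixth cumulant.

Integration by parts gives $1=a-ym_4$ and $3=am_4-ym_6$. Hence
$$u=yD,\qquad D=m_6-m_4^2=6+9u-u^2+w .$$
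Multiply the weight by $e^{\varepsilon x^2}$ and rescale $x$ to restore $m_2=1$. This preserves the one-parameter family of weights. The derivatives at $\varepsilon=0$ are
$$\dot y=2y(2+u),\qquad \dot u=m_6+m_4-2m_4^2=4u-2u^2+w .$$
Differentiating $u=yD$ gives $\dot u\,(D-uD')=2u(2+u)D$, that is,
$$6w=60u^2+10u^3+3u^2w+(4u^2-2u^3)w'+w(uw'-w).$$

Write $c_n=c_n(0)$. Then $c_2=10$, $c_3=15$, and for $n\ge4$
$$6c_n=4(n-1)c_{n-1}-(2n-7)c_{n-2}+\frac{n-2}2\sum_{i+j=n}c_ic_j .$$
If $c_2,\dots,c_{n-1}$ are positive, the last term is at least $5(n-2)c_{n-2}$, which exceeds $(2n-7)c_{n-2}$. By induction, $c_n\ge\frac23(n-1)c_{n-1}>0$. Thus $c_n\ge c^nn!$ for $n\ge2$. ∎
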